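\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{enumitem}
\setlist{itemsep=0pt,topsep=2pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Sublinear testers for all context-free languages}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many characters of a string of length $n$ must be read in order to decide whether it belongs to a fixed context-free language or is far from it in the Hamming distance.

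Regular languages can be tested with a number of queries independent of $n$, while some context-free languages need $\Omega(\sqrt n)$ queries [Alon, Krivelevich, Newman and Szegedy, SICOMP 2001]. Sublinear testers were later found for particular languages, notably the Dyck languages [Parnas, Ron and Rubinfeld, RSA 2003; Fischer, Magniez and Starikovskaya, SODA 2018]. Jackman, Palit and Raskhodnikova recently asked whether some context-free language requires a linear number of queries.

We show that none does. The Hamming distance to any context-free language can be estimated within $o(n)$ using $O(n/2^{(\log n)^{1/20}})$ non-adaptive queries, whose distribution does not depend on the language. The proof rests on a structure theorem: at a random scale, every derivation tree can be rebuilt, changing few letters, from parts whose agreement with the input can be estimated by sampling.
\end{abstract}

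\section{Introduction}
\subsection{Background}
A property tester~\cite{RS96,GGR98} reads a few positions of its input and distinguishes inputs that have a property from inputs that are far from having it. For a language $L$, an \emph{$\eps$-tester} must accept the strings of $L$ and reject the strings of length $n$ whose Hamming distance to $L$ exceeds $\eps n$, in both cases with probability at least $2/3$.

Alon, Krivelevich, Newman and Szegedy~\cite{AKNS} proved that every regular language has an $\eps$-tester whose query complexity is independent of $n$. They also proved that this fails at the next level of the Chomsky hierarchy: the context-free language of concatenations of two even palindromes needs $\Omega(\sqrt n)$ queries. Subsequent upper bounds concern specific languages or subclasses. Parnas, Ron and Rubinfeld~\cite{PRR} tested the two-palindrome language with $\tilde O(\sqrt n)$ queries, and the Dyck languages with $\tilde O(n^{2/3})$ queries. Fischer, Magniez and Starikovskaya~\cite{FMS} lowered the Dyck exponent to any constant above $2/5$. Strauss~\cite{Strauss} and Jackman, Palit and Raskhodnikova~\cite{JPR} showed that $2/5$ is optimal when there are at least two types of parentheses. Constant-query testers are known for some families of one-counter languages~\cite{GV,JPR}.

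Results for the whole class use easier models. Every context-free language has a constant-query tester if the distance allows moving entire substrings~\cite{FMR}. Under the Hamming distance, $\tilde O(\sqrt n)$ queries suffice if the tester is also handed a proof of length $\tilde O(\sqrt n)$~\cite{GGR18}.

\subsection{Motivation and our results}
Dyck languages owe much of their interest to the fact that every context-free language is a homomorphic image of the intersection of a Dyck language with a regular language. This representation does not transfer testers, since the homomorphism can erase the parentheses and their types. To our knowledge, no $o(n)$ bound was known for general context-free languages, or even for linear ones. Jackman, Palit and Raskhodnikova~\cite{JPR} ask whether the worst case is about $\sqrt n$ or polynomially larger, ``perhaps even linear in $n$''. We rule out the linear case.

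\begin{theorem}\label{thm:main}
For every context-free language $L$ there is a non-adaptive randomized algorithm that makes $O(n/2^{(\log n)^{1/20}})$ queries to a string $x$ of length $n$ and, with probability at least $2/3$, outputs a number $\tilde d$ such that
\[
\dist(x,L)\le \tilde d\le \dist(x,L)+O\bigl(n/(\log n)^{1/80}\bigr).
\]
The distribution of the queried set depends only on $n$.
\end{theorem}

Comparing $\tilde d$ with a threshold gives a tester, and even a tolerant one.

\begin{corollary}
For every context-free language $L$ and all constants $0\le\eps'<\eps$, strings at distance at most $\eps' n$ from $L$ can be distinguished from strings at distance more than $\eps n$ with $O(n/2^{(\log n)^{1/20}})$ queries. In particular, $L$ has an $\eps$-tester with $o(n)$ queries.
\end{corollary}

Two-sided error is necessary here, because one-sided testers need $\Omega(n)$ queries already for the Dyck language with one type of parentheses~\cite{AKNS}. The saving in Theorem~\ref{thm:main} exceeds every power of $\log n$ but is not a power of $n$, so the theorem does not decide the comparison with $\sqrt n$ in the question of~\cite{JPR}. We have not optimized the exponents, and we count only queries.

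\subsection{Overview of the paper}
\paragraph{The estimator.}
We estimate the largest number of positions on which a word of $L$ agrees with the input. One would like to sample blocks of the input and maximize, over all derivations, the agreement seen on the sample. This fails because there are so many derivations that one of them can fit the sample by chance. We show that at a random scale a much more restricted optimization suffices. Discarding half of the blocks at that scale then causes only a small error. Our algorithm (Section~\ref{sec:alg}) does so at about $(\log n)^{1/20}$ well-separated scales.

This recursion follows Mao and Rubinstein~\cite{MR}. They speed up the approximation of edit distance by discarding half of the intervals at random scales, where an optimal alignment is nearly straight. Reusing one recursive sample for all candidate alignments appears in~\cite{FMS}. Cutting a derivation tree into a few contexts is classical, and is also the basis of~\cite{GGR18}.

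\paragraph{The structure of derivations.}
An alignment for edit distance can be bent at a cost proportional to the displacement. A derivation cannot: the grammar constrains lengths, and the Hamming distance does not let us shift letters. Moreover, a derivation is a tree and not a path. Section~\ref{sec:plans} deals with both difficulties.

\textit{Paths with many steps.}
A path in a derivation tree produces letters on its left and on its right. The possible pairs of lengths form a cone, up to congruence conditions (Section~\ref{sec:ladders}). Near the boundary of the cone there is little room to correct the path, so we need straightness with small \emph{relative} error in the coordinates of the cone. An entropy argument provides this, except for paths extremely close to the boundary. Those consist of long stretches with a fixed alignment, which we estimate from a separate sample.

\textit{Paths with few steps.}
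Here most letters lie in side subtrees, and the two sides can be treated separately. One constraint survives: using more subtrees on the left consumes more positions on the right. This is a knapsack problem, and we estimate its value through its dual (Section~\ref{sec:scores}).

\textit{Branching.}
A tree may branch at all scales. In that case the grammar is flexible enough to complete most blocks into subtrees of their own. Attaching these subtrees to a new path leads back to the knapsack problem.

\section{Preliminaries}
\subsection{Basic definitions and a reformulation}
We fix $L\subseteq\Sigma^*$ and the input $x\in\Sigma^n$, and assume that $L$ has a word of length $n$. Then $\dist(x,L)$ is the least Hamming distance from $x$ to such a word. All constants, including those in $O(\cdot)$, may depend on $L$. We assume that $n$ is large, since for bounded $n$ the output $n$ satisfies Theorem~\ref{thm:main}. We write $\log$ for $\log_2$.

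We use the double Greibach normal form~\cite{Ros,Eng}: the nonempty words of $L$ are generated by a grammar whose rules have the form
\[
A\to a\qquad\text{or}\qquad A\to aX_1\cdots X_db\quad(d\ge0),
\]
where $a,b$ are letters and the $X_i$ are nonterminals. We assume that every nonterminal derives some word. By a \emph{vertex} of a derivation tree we mean a nonterminal vertex. Its terminal children, which are the first and last letters below it, are its \emph{own letters}.

A \emph{context} from $A$ to $A'$ is a derivation tree of $A\Rightarrow^+uA'v$. The leaf $A'$ is its \emph{hole}, $u$ and $v$ are its \emph{left} and \emph{right parts}, $(|u|,|v|)$ is its \emph{displacement}, and $|u|+|v|$ is its \emph{size}.

A \emph{triple} $\nu=(A,l,r)$, with a nonterminal label $A$ and integers $l,r$, stands for an occurrence of $A$ over the interval $(l,r]$. We put $\pos(\nu)=(l,-r)$. The two entries of $\pos(\nu')-\pos(\nu)$ are the \emph{left} and \emph{right gaps} from $\nu$ to $\nu'$. A context \emph{joins} $\nu$ to $\nu'$ if it has their labels and its displacement is $\pos(\nu')-\pos(\nu)$. We then call $\nu$ and $\nu'$ its top and bottom triples. A triple is a \emph{node} if $0\le l<r\le n$ and $A$ derives a word of length $r-l$. A triple within $[0,n]$ that is joined to a node is itself a node.

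\begin{definition}[Items]
A \emph{closed item} is a node $(A,l,r)$. Its support is $(l,r]$, and its derivations are the derivation trees from $A$ of words of length $r-l$.

An \emph{open item} is a pair of nodes $(A,l,r)$, $(A',l',r')$ joined by a context. Its support consists of its \emph{left side} $(l,l']$ and its \emph{right side} $(r',r]$, and its derivations are the contexts joining the two nodes.

The \emph{size} $|\iota|$ of an item $\iota$ is the size of its support.
\end{definition}

A derivation of an item writes a letter at each position of the support. A \emph{view} is a string $x|_Q$, where $Q$ is an interval and the letters outside $Q$ are replaced by blanks. A \emph{pair} $(\iota,y)$ consists of an item and a view, so there are $n^{O(1)}$ pairs. Its \emph{visible} positions are the non-blank positions of the support. Let $V(\iota,y)$ be the largest number of visible positions on which a derivation of $\iota$ agrees with $y$. If $A_*$ is the start symbol and $\iota_*=(A_*,0,n)$, then
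\[
\dist(x,L)=n-V(\iota_*,x).
\]

A set $\cP$ of items is a \emph{packing} of $\iota$ if some derivation of $\iota$ contains derivations of all members of $\cP$, at their positions and with no rule application in common. These derivations can be exchanged for others independently, which gives the following.

\begin{observation}\label{obs:pack}
The members of a packing $\cP$ of $\iota$ have disjoint supports, and $\sum_{\pi\in\cP}V(\pi,y)\le V(\iota,y)$. Replacing a member of $\cP$ by a packing of that member gives a packing of $\iota$.
\end{observation}

\subsection{Ladders}\label{sec:ladders}
A \emph{component} is a strongly connected component of the graph with an edge from $A$ to every nonterminal occurring in a rule for $A$. It is \emph{branching} if some rule for one of its nonterminals has two occurrences of its nonterminals on the right-hand side.

A \emph{step} is a context whose hole is a child of its root. Both parts of a step are nonempty, and the subtrees at the other nonterminal children are its \emph{side subtrees}. A step belongs to a component if the labels of its root and hole do. A \emph{ladder} is a context made of one or more consecutive steps of one component. A component is \emph{recursive} if it has a step.

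Let $\mathcal S$ be either the set of all steps of a recursive component, or a finite nonempty set of steps whose root-to-hole edges form a strongly connected graph. Fix one of its nonterminals $A_0$. Let $M$ be the monoid consisting of $0$ and the displacements of ladders over $\mathcal S$ from $A_0$ to $A_0$. Let $\cK$ be the closed convex cone, and $\Lambda$ the group, generated by $M$. For each nonterminal $A$ of $\mathcal S$, fix the displacements $p_A$ of a ladder from $A_0$ to $A$ and $q_A$ of a ladder from $A$ to $A_0$. The \emph{phase} of a triple $\nu$ labelled $A$ is $\pos(\nu)-p_A$ modulo $\Lambda$.

\begin{lemma}\label{lem:fill}
The cone $\cK$ is generated by finitely many integer vectors. Triples joined by a ladder over $\mathcal S$ have the same phase. Conversely, there is $c\in\Lambda$ such that triples $\nu,\nu'$ with labels $A,A'$ and the same phase are joined by a ladder over $\mathcal S$ whenever
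\[
\pos(\nu')-\pos(\nu)-q_A-p_{A'}-c\in\cK .
\]
\end{lemma}
\begin{proof}
The words $0^{|u|}1^{|v|}$ with $(|u|,|v|)\in M$ form a context-free language. By Parikh's theorem~\cite{Parikh}, $M$ is therefore a finite union of sets $c_i+\langle P_i\rangle$, where $P_i$ is finite and $\langle\cdot\rangle$ denotes the generated monoid. Let $F$ consist of all the $c_i$ and all elements of the $P_i$. Then $F$ generates both $\cK$ and $\Lambda$, and $\sum_i c_i+\langle F\rangle\subseteq M$.

Every point of $\cK\cap\Lambda$ is an element of $\langle F\rangle$ plus a point of $\Lambda$ of the form $\sum_{f\in F}\theta_ff$ with $0\le\theta_f<1$. There are finitely many points of the latter form, and each is an integer combination of $F$. So for a large integer $N$ the vector $c=\sum_ic_i+N\sum_{f\in F}f$ satisfies $c+(\cK\cap\Lambda)\subseteq M$.

If a ladder from $A$ to $A'$ has displacement $d$, then $p_A+d+q_{A'}$ and $p_{A'}+q_{A'}$ lie in $\Lambda$. Thus $d\equiv p_{A'}-p_A$, and the phase is preserved. Conversely, suppose that the phases agree and put $d=\pos(\nu')-\pos(\nu)$. Then $d-q_A-p_{A'}-c\in\Lambda$. If this vector is also in $\cK$, then $d-q_A-p_{A'}\in M$, and we can go from $A$ to $A'$ through $A_0$.
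\end{proof}

Now consider a recursive component. Its cone contains a vector with both entries positive. If $\cK$ is two-dimensional, choose integer linear forms with $\cK=\{\varphi_1\ge0,\varphi_2\ge0\}$. If $\cK$ is a ray, let $\varphi_1=\varphi_2$ be a nonzero integer form that vanishes on it. Let $\psi_i(A)$ be the minimum of $\varphi_i(d)$ over the displacements $d$ of ladders from $A_0$ to $A$. The minimum exists because $\varphi_i(d+q_A)\ge0$. The \emph{coordinates} of a triple $\nu$ labelled $A$ are
\[
z_i(\nu)=\varphi_i(\pos(\nu))-\psi_i(A),\qquad i=1,2 .
\]

\begin{lemma}\label{lem:geo}
There are positive integer constants $C$ and $P$ such that the following holds in every recursive component. Here $\nu,\nu'$ are triples of the same phase, with left gap $d_1$ and right gap $d_2$.
\begin{enumerate}[label=(\alph*)]
\item A step increases each $z_i$ by a nonnegative integer, at most a constant times its size. If $\cK$ is a ray, the increase is zero.
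\item Suppose that $\cK$ is two-dimensional. Then $\pos=\Gamma z+O(1)$ for a fixed nonnegative matrix $\Gamma$. Moving an endpoint of a triple by a multiple of $P$ preserves its phase. A ladder joins $\nu$ to $\nu'$ if $z_i(\nu')-z_i(\nu)\ge C$ for both $i$.
\item If $(1,0)\in\cK$, then $\cK$ is two-dimensional, and a ladder joins $\nu$ to $\nu'$ if $d_2\ge C$ and $d_1\ge Cd_2$. If also $(0,1)\in\cK$, it suffices that $d_1,d_2\ge C$.
\item If some step has a left part longer than $C$, then $(1,0)\in\cK$. A left part whose side subtrees are as short as possible has length at most $C$.
\end{enumerate}
Parts (c) and (d) also hold with left and right exchanged. The cone of a branching component is the whole quadrant.
\end{lemma}
\begin{proof}
A step from $A$ to $A'$ with displacement $d$ increases $z_i$ by $\varphi_i(d)+\psi_i(A)-\psi_i(A')$. This is nonnegative by the minimality of $\psi_i(A')$. If $\cK$ is a ray, all ladders from $A_0$ to $A$ have the same value $-\varphi_i(q_A)$, so the increase is zero.

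For (b), let $\Gamma$ be the inverse of $(\varphi_1,\varphi_2)$. It maps the quadrant onto $\cK$, so it is nonnegative. The group $\Lambda$ has rank two, so it contains $P\mathbb Z^2$ for some $P$. The statements about joining in (b) and (c) follow from Lemma~\ref{lem:fill}, since the vectors $q_A+p_{A'}+c$ are bounded. In (c) we use that $\cK$ contains both $(1,0)$ and a positive vector.

For (d), a sufficiently long left part has a side subtree whose label derives infinitely many words. Then $M$ contains vectors with a fixed second entry and an unbounded first entry, so $(1,0)\in\cK$. The second statement of (d) holds for large $C$. Finally, every nonterminal of a recursive component derives infinitely many words, so a branching component has steps with arbitrarily long left parts and steps with arbitrarily long right parts.
\end{proof}

Two triples are \emph{congruent} if they have the same label and their endpoints agree modulo $P$.

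Call $\varphi_i$ \emph{oblique} if both of its coefficients are nonzero. They then have opposite signs, say $\varphi_i(1,0)>0>\varphi_i(0,1)$. Hence $(0,1)\notin\cK$, all right parts of steps have length at most $C$, and
\begin{equation}\label{eq:oblique}
\text{a step that increases $z_i$ by $\Delta$ has size $O(\Delta+1)$.}
\end{equation}
In particular, only finitely many steps leave $z_i$ unchanged. View them as the edges of a graph on the nonterminals. The edges inside one strongly connected component of this graph, if there are any, form a \emph{rail}. A ladder whose steps all lie in one rail is a \emph{rail ladder}. Each rail has its own notion of phase, given by Lemma~\ref{lem:fill}.

\begin{lemma}\label{lem:rail}
After enlarging $C$, the following holds.
\begin{enumerate}[label=(\alph*)]
\item If a ladder has $k\ge C$ steps and increases some $z_i$ by $\Delta\le k/2$, then it splits into $O(\Delta+1)$ rail ladders and some single steps of total size $O(\Delta+1)$.
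\item Two triples with the same phase in a rail have a gap vector within $O(1)$ of a fixed line of positive slope through the origin. A ladder of the rail joins them if their left gap is at least $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\varphi_i$ is not oblique, it is a positive multiple of one of the two entries, and $k$ steps increase $z_i$ by at least $k-O(1)$. So $\varphi_i$ is oblique in (a). At most $\Delta$ steps increase $z_i$, and by \eqref{eq:oblique} they have total size $O(\Delta)$. Between two of them, the ladder moves to a new strongly connected component of the above graph only $O(1)$ times. This proves (a).

The cone and the group of a rail lie on the line $\varphi_i=0$, which has positive slope. So (b) follows from Lemma~\ref{lem:fill}.
\end{proof}

\subsection{Sampling blocks}
Divide $[n]$ into consecutive blocks, and choose each block independently with probability $p$. Suppose that we have numbers $v_c\in[0,w_c]$, each attached to a set $N_c$ of at most four blocks. Their \emph{sampled sum} is the sum of $p^{-|N_c|}v_c$ over those $c$ for which all blocks of $N_c$ are chosen.

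\begin{lemma}\label{lem:sample}
Suppose that $\sum_cw_c\le W$, and that $\sum_{c:\,Q\in N_c}w_c\le D$ for every block $Q$. Then the sampled sum differs from $\sum_cv_c$ by more than $\theta$ with probability at most $2\exp(-\theta^2p^8/(2WD))$.
\end{lemma}
\begin{proof}
The sampled sum is unbiased. Changing the choice of $Q$ changes it by at most $b_Q=p^{-4}\sum_{c:\,Q\in N_c}w_c$, and $\sum_Qb_Q^2\le4p^{-8}WD$. McDiarmid's inequality~\cite{McD} bounds the probability by $2\exp(-2\theta^2/\sum_Qb_Q^2)$.
\end{proof}

\section{An estimator for the distance to $L$}\label{sec:alg}
We use the following parameters, which depend only on $n$:
\[
\ell=\lceil(\log n)^{1/20}\rceil,\qquad g=\lceil(\log n)^{1/16}\rceil,\qquad \delta=1/g,\qquad G=\lceil\log^2n\rceil,
\]
\[
Z=2^{9\ell},\qquad \eta=\delta/Z,\qquad h=\Bigl\lfloor\frac{\log n}{8\ell\log G}\Bigr\rfloor .
\]
For $1\le j\le\ell$, the \emph{scales of level $j$} are the $h$ numbers $T=G^t$ with $2jh<t\le2jh+h$. At scale $T$, the \emph{blocks} are the consecutive intervals of length $B=2g^2T$ that partition $[n]$; the last one may be shorter. For $0\le j\le\ell$, put $S_j=G^{2jh+h+2}$. For large $n$ and every scale $T$ of level $j$ we have
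\begin{equation}\label{eq:par}
g^6\le G,\qquad \ell/h\le\delta^{14},\qquad T\ge Z^2,\qquad GS_{j-1}\le T,\qquad G^2T\le S_j\le\sqrt n .
\end{equation}
In particular $\eta T\to\infty$ and $B+1\le\delta GT$.

Algorithm~\ref{alg:main} uses two kinds of \emph{scores}, both constructed in Section~\ref{sec:scores}. The score $\rho$ is that of Theorem~\ref{thm:rho}. The score $s_j$ is that of Theorem~\ref{thm:score}, applied to the scale $T_j$, the set $R_j$ and the function $f=\hat V_{j-1}$.

\begin{algorithm}[ht]
\caption{\textsc{Distance}$(L,n)$}\label{alg:main}
Input: string $x$ of length $n$
\begin{enumerate}
\item Divide $[n]$ into blocks of length $g^2$. Put each block in $R_0$ independently with probability $2^{-\ell}$.
\item For each $j=1,\dots,\ell$ independently, choose a uniformly random scale $T_j$ of level $j$. Put each block at this scale in $R_j$ independently with probability $1/2$.
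\item Let $R=R_0\cup(R_1\cap\dots\cap R_\ell)$. If $|R|>20n/2^\ell$, output $n$ and stop. Otherwise query $R$.
\item Output $n-\hat V_\ell(\iota_*,x)$, where $\hat V_0=V$ and
\[
\hat V_j(\iota,y)=\max_{\cP\text{ packing of }\iota}\ \sum_{\pi\in\cP}\max\{\rho(\pi,y),s_j(\pi,y)\}.
\]
\end{enumerate}
\end{algorithm}

The functions $\hat V_j$ are defined on all pairs, but the algorithm evaluates only the values it needs. We will see that these depend only on the queried letters.

\subsection{Selections and plans}
Fix a scale $T$. We describe two restricted ways of filling an open item with smaller items. In both, $\pi=(\nu,\nu')$ is an open item whose labels lie in one component, $I$ and $J$ are its left and right sides, and $y$ is a view. An item \emph{matches} $\pi$ if it is open, its labels lie in that component, and its nodes have the phase of $\nu$.

\paragraph{Frames.}
The item $\pi$ is \emph{balanced} if its cone is two-dimensional, $|I|,|J|\ge GT$, $|\pi|\le gGT$, and $z_i(\nu')-z_i(\nu)>\eta GT$ for both $i$. For such an item we normalize the coordinates of a triple $\mu$ to
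\[
Y_i(\mu)=G\cdot\frac{z_i(\mu)-z_i(\nu)}{z_i(\nu')-z_i(\nu)} .
\]
A \emph{square} is a set $a+[0,g]^2\subseteq[0,G]^2$ with corner $a\in\mathbb Z^2$. Its \emph{cell} is the set of items $(\mu,\mu')$ that match $\pi$ and satisfy $Y(\mu),Y(\mu')\in a+[1,g-1]^2$. Write $\one=(1,1)$. A \emph{run} consists of $g^4$ squares with corners $a+qg\one$, $0\le q<g^4$. It starts at $a$ and ends at $a+g^5\one$. A \emph{frame} is a sequence of runs, each starting, in both coordinates, at or after the end of the previous one.

A \emph{frame selection} of $(\pi,y)$ chooses a frame and at most one item from the cell of each of its squares. Each chosen item is paired with the view $y$.

\paragraph{Knapsacks.}
Let $C_1=C(C+P)$. The item $\pi$ is \emph{left-oriented} if its cone contains $(1,0)$ and $|J|\ge C_1$. A block $Q$ of length $B$ is \emph{usable} if $Q\subseteq I$ and at least $C|J|$ positions of $I$ lie to the right of $Q$. An \emph{option} for $Q$ is an item that matches $\pi$, whose left side lies in $Q$ and avoids the first $C_1$ positions of $Q$, and whose right side lies in $J$. Its \emph{weight} is $C_1$ plus the length of its right side. The \emph{capacity} of $\pi$ is $|J|-C_1$.

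A \emph{knapsack selection} of $(\pi,y)$ chooses at most one option for each usable block, with total weight at most the capacity. The option for $Q$ is paired with the view $y|_Q$, so the letters on its right side are ignored. Right-oriented items and their knapsack selections are defined by the mirror image.

\begin{lemma}\label{lem:place}
Let $\pi$ be left-oriented. Suppose that for some usable blocks $Q$ we are given a ladder of the component, with a top triple of the phase of $\nu$, whose left part falls in $Q$ and avoids its first $C_1$ positions. Suppose that the lengths of the right parts, each increased by $C_1$, sum to at most the capacity. Then the right parts can be shifted by multiples of $P$ so that the ladders derive options that form a packing of $\pi$.
\end{lemma}
\begin{proof}
Start at $\nu$ and take the ladders from left to right. Shift the right part of the next ladder so that the right gap from the current triple to its top lies in $[C,C+P)$. The left gap is at least $C_1$, so Lemma~\ref{lem:geo}(c) joins the two triples. Continue from the bottom of the ladder. After the last ladder, the right gap to $\nu'$ is between $C_1$ and $|J|$, and the left gap is at least $C|J|$. So we can join the last triple to $\nu'$. All the triples involved are then joined to $\nu'$, and hence are nodes.
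\end{proof}

A \emph{selection} is a frame selection or a knapsack selection. It is a set $\cF$ of pairs. For a function $f$ on pairs we write $f(\cF)$ for the sum of $f$ over $\cF$.

\begin{lemma}\label{lem:sound}
Every selection $\cF$ of $(\pi,y)$ satisfies $V(\cF)\le V(\pi,y)$. It has at most $|\pi|/T$ members, and their items have total size at most $|\pi|$. Their visible positions are visible in $(\pi,y)$.
\end{lemma}
\begin{proof}
Consider a frame selection. From $\nu$ to the first chosen item, between consecutive items, and from the last item to $\nu'$, both normalized coordinates increase by at least $1$. So both $z_i$ increase by at least $\eta T\ge C$. By Lemma~\ref{lem:geo}(b), the chosen items form a packing of $\pi$. There are at most $G/g\le|\pi|/T$ of them.

In a knapsack selection, shifting the ignored sides of the options does not change their values. By Lemma~\ref{lem:place} we can shift them into a packing of $\pi$. There are at most $|\pi|/B$ options. In both cases Observation~\ref{obs:pack} gives the remaining claims.
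\end{proof}

We can now state the guarantees of the two scores.

\begin{theorem}\label{thm:rho}
There are scores $\rho(\pi,y)\ge0$, computable from the letters of $x$ in $R_0$, such that with probability at least $1-n^{-2}$ the following holds for all pairs. We have $\rho(\pi,y)\le V(\pi,y)$, and if a rail ladder derives $\pi$ with $a$ agreements with $y$, then $\rho(\pi,y)\ge a-O(\delta|\pi|+Z)$.
\end{theorem}

\begin{theorem}\label{thm:score}
Fix a scale $T$ and a function $f$ on pairs. Let $R'$ contain each block independently with probability $1/2$. There are scores $s(\pi,y)\ge0$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The score $s(\pi,y)$ is computable from the values of $f$ on pairs whose visible positions lie in $R'$ and are visible in $(\pi,y)$.
\item If $0\le f\le V$, then with probability at least $1-n^{-2}$, all pairs satisfy $s(\pi,y)\le V(\pi,y)$, and $s(\pi,y)\ge f(\cF)-O(\delta|\pi|+\delta GT)$ for every selection $\cF$ of $(\pi,y)$.
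\end{enumerate}
\end{theorem}

\begin{definition}[Plan]
A \emph{plan} for $(\iota,y)$ at scale $T$ is a packing of $\iota$ in which each member $\pi$ is equipped either with a rail ladder deriving it or with a selection of $(\pi,y)$. Its \emph{value} is the total number of agreements of the rail ladders with $y$, plus the sum of $V(\cF)$ over its selections $\cF$. Its \emph{cost} is $Z$ for each rail ladder plus $\delta GT$ for each selection.
\end{definition}

By Lemma~\ref{lem:sound}, the value of a plan is at most $V(\iota,y)$. Our structure theorem, proved in Section~\ref{sec:plans}, says that at most scales some plan comes close to this.

\begin{theorem}\label{thm:plan}
For every pair $(\iota,y)$ and every level $j$, there are plans, one at each scale of level $j$, that have cost $O(\delta|\iota|)$ each and average value at least $V(\iota,y)-O(\delta|\iota|+S_j)$.
\end{theorem}

\subsection{Recursion (proof of Theorem~\ref{thm:main})}
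\paragraph{Complexity.}
By Theorem~\ref{thm:score}(a) and induction on $j$, the value $\hat V_j(\iota,y)$ is determined by the letters in $R_0$ and the visible letters of $(\iota,y)$ in $R_1\cap\dots\cap R_j$. So the output can be computed from the queries. The expected size of $R$ is at most $2n/2^\ell$, so the algorithm stops in Step~3 with probability at most $1/10$. It never makes more than $20n/2^\ell$ queries.

\paragraph{Correctness.}
Let $\cE_0$ be the event that the conclusion of Theorem~\ref{thm:rho} holds. Let $\cE_j$ be the event that $\cE_{j-1}$ holds and that the conclusion of Theorem~\ref{thm:score}(b) holds for $s_j$. By Observation~\ref{obs:pack}, on $\cE_j$ we have $0\le\hat V_j\le V$. The choices $T_j,R_j$ are independent of $\hat V_{j-1}$ and $\cE_{j-1}$. Hence $\Pr[\cE_\ell]\ge1-(\ell+1)/n^2$.

Define
\[
e_j(\iota,y)=\mathbb E\bigl[(V(\iota,y)-\hat V_j(\iota,y))\cdot 1_{\cE_j}\bigr].
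\]
We claim that $e_j(\iota,y)\le c\,(j\delta|\iota|+S_j)$ for a constant $c$. This is clear for $j=0$. For $j\ge1$, condition on $T_j=T$ and take the plan of Theorem~\ref{thm:plan}. Let $v_T$ be its value and $\cF_T$ the union of its selections. Using its packing in the definition of $\hat V_j$, on $\cE_j$ we get
\[
V(\iota,y)-\hat V_j(\iota,y)\le\bigl(V(\iota,y)-v_T\bigr)+(V-\hat V_{j-1})(\cF_T)+O(\delta|\iota|).
\]
All terms on the right are nonnegative on $\cE_{j-1}$, and $\cF_T$ does not depend on the choices at lower levels. So for a constant $c_0$ that does not depend on $c$,
\[
e_j(\iota,y)\le c_0(\delta|\iota|+S_j)+\mathbb E_T\bigl[e_{j-1}(\cF_T)\bigr].
\]
By the induction hypothesis, Lemma~\ref{lem:sound} and \eqref{eq:par},
\[
e_{j-1}(\cF_T)\le c\bigl((j-1)\delta|\iota|+S_{j-1}|\iota|/T\bigr)\le c\,(j-\tfrac12)\,\delta|\iota| .
\]
The claim follows with $c=2c_0$.

By Markov's inequality, with probability at least $9/10-o(1)$ we have
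\[
0\le V(\iota_*,x)-\hat V_\ell(\iota_*,x)\le10c\,(\ell\delta n+\sqrt n)=O\bigl(n/(\log n)^{1/80}\bigr).
\]
Together with the bound on stopping in Step~3, this proves Theorem~\ref{thm:main}.\qed

\section{Algorithms for the scores}\label{sec:scores}
In this section each failure probability is $n^{-\omega(1)}$, so a union bound over the $n^{O(1)}$ pairs is harmless.

\subsection{Rails (proof of Theorem~\ref{thm:rho})}
Suppose that a ladder of some rail derives $\pi=(\nu,\nu')$. Cut the left side of $\pi$ into segments of length $g$, ignoring the remainder. The \emph{cell} of a segment consists of the items that are derived by a ladder of this rail, have the phase of $\nu$ in the rail, and whose left side lies in the segment and avoids its first and last $C$ positions. Let $v_c$ be the maximum of $V(\cdot,y)$ over the cell $c$, or zero if the cell is empty.

By Lemma~\ref{lem:rail}(b), any choice of at most one item from each cell is a packing of $\pi$. So $\sum_cv_c\le V(\pi,y)$. Conversely, take a ladder of the rail that derives $\pi$ with $a$ agreements. Its steps have size $O(1)$. The steps whose left parts lie in the permitted portion of a segment derive an item of its cell. This accounts for all but $O(|\pi|/g+g)$ steps, so $\sum_cv_c\ge a-O(\delta|\pi|+g)$.

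Attach $v_c$ to the blocks of length $g^2$ that meet the supports of the items in its cell. By Lemma~\ref{lem:rail}(b), the right sides of these items lie in one interval of length $O(g)$, and each block is attached to $O(g)$ cells. So each cell is attached to at most four blocks, and Lemma~\ref{lem:sample} applies with $p=2^{-\ell}$, $w_c=O(g)$, $W=O(|\pi|)$ and $D=O(g^2)$. The sampled sum is computable from the letters in $R_0$.

Put $\theta=\delta|\pi|+Z$. Since $\theta^2\ge4\delta|\pi|Z$, the sampled sum has error more than $\theta$ with probability at most $2\exp(-\Omega(\delta^32^\ell))=n^{-\omega(1)}$. Let $\rho(\pi,y)$ be the maximum of zero and of the sampled sum minus $\theta$, over all rails that derive $\pi$. This score has the required properties.\qed

\subsection{Selections (proof of Theorem~\ref{thm:score})}
We define a frame score for balanced items, and a knapsack score for each orientation that an item has. The score $s$ is the maximum of these and zero. Part (a) will be clear from the definitions. For (b) we assume $0\le f\le V$.

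\paragraph{The frame score.}
Let $\pi$ be balanced and fix a frame. For each of its squares let $v_c$ be the maximum of $f(\cdot,y)$ over the cell, or zero if the cell is empty. Attach $v_c$ to the blocks that meet the supports of the items in the cell. The \emph{frame score} is the largest sampled sum over all frames, minus $\delta|\pi|$.

By Lemma~\ref{lem:geo}(b), there is an affine function $\Phi$, nondecreasing in both arguments, such that the left endpoint of a triple $\mu$ is $\Phi(Y(\mu))+O(1)$. Adding $\one$ to the argument increases $\Phi$ by $(|I|+O(1))/G$, which lies in $[T/2,2gT]$. So for the square with corner $a$, all left sides of items in its cell lie in $(\Phi(a),\Phi(a+g\one)]$. Within one frame these intervals are disjoint, and their lengths are between $gT/2$ and $B$. The same holds for the right sides.

It follows that each cell is attached to at most four blocks, and each block to $O(g)$ cells of the frame. We can take $w_c=2g|\pi|/G$, $W=2|\pi|$ and $D=O(g^2|\pi|/G)$ in Lemma~\ref{lem:sample}. The sampled sum has error more than $\delta|\pi|$ with probability at most $2\exp(-\Omega(\delta^4G))$.

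A frame has at most $G/g^5$ runs, and each run is determined by its starting point. So there are at most $\exp(O(\delta^5G\log G))$ frames. Since $\delta\log G=o(1)$ and $\delta^4G=\omega(\log n)$, with probability $1-n^{-\omega(1)}$ all frames have error at most $\delta|\pi|$. The largest value of $\sum_cv_c$ over all frames is the largest value of $f(\cF)$ over all frame selections. So the frame score is at most this value and at least this value minus $2\delta|\pi|$. By Lemma~\ref{lem:sound} it is at most $V(\pi,y)$.

\paragraph{The knapsack score.}
Let $\pi$ be left-oriented with capacity $b$; the other orientation is symmetric. Let $\mathrm{OPT}$ be the largest value of $f(\cF)$ over its knapsack selections. An option $o$ for $Q$ has a weight $w(o)\ge1$ and a gain $f(o,y|_Q)\in[0,B]$. Give each usable block an additional null option with weight and gain zero. For $\lambda\ge0$ put
\[
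v_Q(\lambda)=\max_o\bigl(f(o,y|_Q)-\lambda w(o)\bigr)\in[0,B],\qquad U(\lambda)=\lambda b+\sum_Qv_Q(\lambda).
\]

Consider the linear relaxation of the knapsack problem, in which each block chooses a convex combination of its options. By duality, its value is $\min_{\lambda\ge0}U(\lambda)$. If there are $m$ usable blocks, the program has $m+1$ constraints besides nonnegativity. So an optimal vertex has at most $m+1$ nonzero variables, and at most one block uses two options. Giving that block its null option loses at most $B$. Thus $\mathrm{OPT}\le\min_\lambda U(\lambda)\le\mathrm{OPT}+B$.

The minimum is attained in $[0,B]$, and rounding $\lambda$ up to a multiple of $1/n$ increases $U$ by at most $1$. So the minimum of $U$ over $\lambda\in\{0,1/n,2/n,\dots,n\}$ lies in $[\mathrm{OPT},\mathrm{OPT}+B+1]$.

Attach $v_Q(\lambda)$ to the single block $Q$, and let $\hat U(\lambda)$ be $\lambda b$ plus the sampled sum. Put $\theta=\delta|\pi|+\delta GT$. The \emph{knapsack score} is the minimum of $\hat U$ over the above values of $\lambda$, minus $\theta+B+1$. Apply Lemma~\ref{lem:sample} with $W=|\pi|$ and $D=B$. Since $\theta^2\ge4\delta^2|\pi|GT$, each $\hat U(\lambda)$ has error more than $\theta$ with probability at most $2\exp(-\Omega(\delta^4G))=n^{-\omega(1)}$. If none does, the score lies in $[\mathrm{OPT}-3\theta,\mathrm{OPT}]$. By Lemma~\ref{lem:sound}, $\mathrm{OPT}\le V(\pi,y)$.\qed

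\section{Existence of good plans}\label{sec:plans}
In this section we prove Theorem~\ref{thm:plan}. If $|\iota|\le S_j$ we use empty plans, so assume that $|\iota|>S_j$. Fix a derivation $\cD$ of $\iota$ with $V(\iota,y)$ agreements.

Together with each selected item we will construct a derivation of it. A position is \emph{kept} if one of these derivations, or one of the rail ladders of the plan, writes there the same letter as $\cD$. For an option we count only the positions in its block. The other positions of $\iota$ are \emph{lost}. The value of the plan is at least $V(\iota,y)$ minus the number of lost positions, so it suffices to bound this number and the cost.

\subsection{Cutting the derivation}
The \emph{size} of a vertex of $\cD$ is the number of positions of $\iota$ below it. Its \emph{heavy child} is the child that is or contains the hole, if there is one, and otherwise a nonterminal child of largest size. If a vertex and its heavy child are labelled in the same component, they define a step. These steps form maximal ladders, which we call \emph{chains}.

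There are at most $|\iota|$ steps in all chains together. A position belongs to at most $\log n+2$ chains. Indeed, for each of them except at most one it lies in a side subtree, which is entered through a non-heavy edge, and each non-heavy edge after the first at least halves the size.

For $t\ge0$, cut each chain, starting at its top, into groups of $G^t$ steps, ignoring an incomplete last group. These groups are the \emph{windows of order $t$}. If a window $W$ has $k_W$ steps and increases $z_i$ by $\Delta_i(W)$, put
\[
\beta_i(W)=\eta+\Delta_i(W)/k_W .
\]
A window $W$ of positive order consists of $G$ \emph{subwindows} $w$ of the previous order, and $\beta_i(W)$ is the average of the $\beta_i(w)$. Define
\[
\kappa(W)=\sum_{i=1,2}\Bigl(\ln\beta_i(W)-\frac1G\sum_w\ln\beta_i(w)\Bigr).
\]
Both terms are nonnegative by concavity.

\begin{lemma}\label{lem:entropy}
The sum of $k_W\kappa(W)$ over all windows of all positive orders is $O(\ell|\iota|)$.
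\end{lemma}
\begin{proof}
For each $i$ the sum telescopes. Since $\beta_i\ge\eta$ on single steps, it is at most the sum of $k_W\ln(\beta_i(W)/\eta)$ over the inclusion-maximal windows, including those of order $0$. These windows partition the chains. Let $k\le|\iota|$ be their total number of steps, and $\Delta$ their total increase of $z_i$. By Lemma~\ref{lem:geo}(a), $\Delta=O(|\iota|\log n)$. By concavity, and because $k\ln(1+a/k)$ increases with $k$, the sum is at most
\[
k\ln\Bigl(1+\frac{\Delta}{\eta k}\Bigr)\le|\iota|\ln\Bigl(1+\frac{O(\log n)}{\eta}\Bigr)=O(\ell|\iota|).\qedhere
\]
\end{proof}

Now fix a scale $T=G^t$ of level $j$, and put $S=G^2T<|\iota|$. An edge of $\cD$ is an \emph{exit} if its ends are labelled in different components. The \emph{marked} ancestors of a position are its parent and both ends of every exit above it. A position is \emph{bad} if it has a marked ancestor of size in $(T,S]$. Each position has $O(1)$ marked ancestors, and each of them makes it bad for at most two values of $t$.

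\begin{observation}\label{obs:bad}
The average number of bad positions over the scales of level $j$ is $O(|\iota|/h)=O(\delta|\iota|)$.
\end{observation}

Let $C_2\ge C_1$ be a constant, to be fixed in Lemma~\ref{lem:branch}.

\begin{lemma}\label{lem:cut}
Let $N=|\iota|/(GT)$. The derivation $\cD$ contains $O(N)$ disjoint \emph{pieces} that cover all but $O(N)$ positions and are of the following types.
\begin{enumerate}[label=(\alph*)]
\item \emph{Dense windows}: windows of order $t+1$ and size at most $gGT$.
\item \emph{Sparse ladders}: ladders with at least $C_2$ steps, whose side subtrees have size at most $S$ and do not contain the hole. Together they have $O(\delta|\iota|)$ steps.
\item \emph{Closed pieces}: complete subtrees of size at most $S$ that do not contain the hole.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a vertex \emph{large} if its size exceeds $S$, or if it is or contains the hole. The large vertices form a tree that contains the root and has $O(|\iota|/S)$ leaves. Call a large vertex \emph{plain} if it has exactly one large child, and this child is labelled in the same component. That child is then heavy, so a plain vertex defines a step of a chain. We call this step plain as well. Distinct plain steps have disjoint supports.

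A downward path has $O(1)$ exits. Hence there are $O(|\iota|/S)$ large vertices that are not plain, and $O(|\iota|/S)$ maximal sequences of consecutive plain steps. In each sequence, all but at most $2GT$ steps lie in windows of order $t+1$ contained in the sequence. Those of these windows that have size at most $gGT$ are the dense windows, and there are at most $N$ of them. The others have at most $\delta|\iota|$ steps in total. So the plain steps outside the dense windows form $O(N)$ maximal ladders, with at most $\delta|\iota|+O(GT|\iota|/S)=O(\delta|\iota|)$ steps in total. Those with at least $C_2$ steps are the sparse ladders.

Only $O(N)$ large vertices are not the root of a step in a dense window or a sparse ladder. The subtrees at their non-large children are the closed pieces. The only uncovered positions are the own letters of these $O(N)$ vertices.
\end{proof}

The pieces derive a packing of $\iota$. By Observation~\ref{obs:pack}, we may construct a plan for each piece separately.

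\subsection{Dense windows}
\begin{lemma}\label{lem:dense}
A dense window $W$ with $\kappa(W)\le\delta^{12}$ has a plan of cost $O(\delta GT)$ that loses an $O(\delta)$ fraction of its positions.
\end{lemma}
\begin{proof}
First suppose that $\Delta_i(W)\le\eta GT$ for some $i$. By Lemma~\ref{lem:rail}(a), the window consists of $O(\eta GT)$ rail ladders and $O(\eta GT)$ other letters. These rail ladders form a plan of cost $O(Z\eta GT)=O(\delta GT)$, which loses only the other letters.

Otherwise $W$ derives a balanced item $\pi$, because each of its $GT$ steps has letters on both sides. Let $\nu_0,\dots,\nu_G$ be the nodes that bound its subwindows, and let $Y^w=Y(\nu_w)$. Define the \emph{deviation} of the $w$-th subwindow as $d_w=\|Y^w-Y^{w-1}-\one\|_1$.

For each $i$, the numbers $q_w=\beta_i(w)/(G\beta_i(W))$ form a probability distribution. The $i$-th term of $\kappa(W)$ is the relative entropy $\sum_w\frac1G\ln\frac{1/G}{q_w}$. By Pinsker's inequality, $\sum_w|q_w-1/G|\le\sqrt2\,\delta^6$. Since $\beta_i(W)>2\eta$, we have
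\[
|Y_i^w-Y_i^{w-1}-1|=\frac{|\beta_i(w)-\beta_i(W)|}{\beta_i(W)-\eta}\le2G\,|q_w-1/G| .
\]
Therefore $\sum_wd_w\le6\delta^6G$.

Cut the sequence of subwindows into groups of $g^5+g$, ignoring the remainder. Call a group \emph{straight} if its deviations sum to at most $1$. At most $6\delta^6G$ groups are not straight. Consider a straight group that starts at $\nu_u$, and let $a$ be $Y^u$ rounded up in both coordinates. Then
\[
Y^{u+m}\in a+m\one+[-2,1]^2\qquad\text{for }0\le m\le g^5+g .
\]
So the run starting at $a$ lies between $Y^u$ and $Y^{u+g^5+g}$ in both coordinates, and the runs of all straight groups form a frame. For $0\le q<g^4$, the item $(\nu_{u+qg+3},\nu_{u+(q+1)g-2})$ belongs to the cell of the square with corner $a+qg\one$. We select all these items, with their derivations from $\cD$. This is one selection, of cost $\delta GT$.

In a straight group we lose $5g^4+g$ subwindows. The other groups and the remainder contain $O(\delta^6G\cdot g^5+g^5)$ subwindows. So $O(\delta G)$ subwindows are lost in total. By Lemma~\ref{lem:geo}(b), the size of the $w$-th subwindow is at most $(1+d_w)(|\pi|+O(1))/G+O(1)$. Summing over the lost subwindows gives $O(\delta|\pi|)$.
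\end{proof}

\subsection{Components without branching}
\begin{lemma}\label{lem:nonbranch}
Consider a piece of size $M$ whose root is labelled in a component that is not branching.
\begin{enumerate}[label=(\alph*)]
\item If it is a closed piece, all but at most $T$ of its positions are bad.
\item If it is a sparse ladder with $k$ steps, it has a plan with at most two selections and no rail ladders that loses, apart from bad positions, $O(k+\delta M+B)$ positions.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The vertices labelled in the component of the root form a path. For any position, its lowest ancestor on this path is marked and has size at most $S$. If the position is not bad, this ancestor has size at most $T$. All such positions lie below the highest vertex of the path that has size at most $T$.

(b) Let the ladder derive $\pi=(\nu,\nu')$, with sides $I$ and $J$. Every side subtree is entered through an exit. So a side subtree of size more than $T$ consists of bad positions, and each step has $O(T)$ positions that are not bad.

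Call a side \emph{long} if its length exceeds $(2C+P)k$. We give up the sides that are not long, losing $O(k)$ positions. By Lemma~\ref{lem:geo}(d), the cone contains $(1,0)$ if $I$ is long, and $(0,1)$ if $J$ is long.

If only one side is long, we use $\pi$ itself for that side. If both are long, choose a triple $\nu''$ congruent to $\nu$ such that the right gap from $\nu$ to $\nu''$ and the left gap from $\nu''$ to $\nu'$ lie in $[Ck,Ck+P)$. The other two gaps are at least $Ck$. By Lemma~\ref{lem:geo}(c), the items $(\nu,\nu'')$ and $(\nu'',\nu')$ form a packing of $\pi$. We use the first for $I$ and the second for $J$.

By symmetry it remains to treat a long left side. In both cases we have a left-oriented item $\pi'$ with the phase of $\nu$. Its left side is $I$ without $O(k)$ positions. Its right side has length $O(k)$ and at least $\min\{|J|,Ck\}$. So its usable blocks cover all but $O(k+B)$ positions of $I$.

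In the original ladder, replace every side subtree on the right by a shortest one with the same label. The right parts now have total length at most $\min\{|J|,Ck\}$. For each usable block $Q$, take the steps whose left parts lie in $Q$, and drop the first $2C_1$ of them. The remaining steps, if any, form a ladder. Give it the top triple that its first step has in $\cD$, which has the phase of $\nu$.

Every dropped step has a letter on each side. Hence the new ladder avoids the first $C_1$ positions of $Q$. Moreover, each new ladder comes with $2C_1$ unused letters on the right, so the total weight is within the capacity of $\pi'$. Lemma~\ref{lem:place} turns these ladders into a knapsack selection.

In each usable block we lose positions of at most $2C_1+2$ steps, and $O(T)$ of these positions are not bad. There are at most $M/B$ usable blocks, and $T/B\le\delta$.
\end{proof}

\subsection{Branching components}
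We need two operations on derivations. The first completes an interval to a short derivation, and the second attaches a derivation to a ladder.

\begin{lemma}\label{lem:complete}
Take a derivation of a node $\nu$ and a nonempty interval $Q$ in its support. Suppose that at most $q$ positions of $Q$ have a parent whose interval is not contained in $Q$. Then there is a derivation that writes the same letters on $Q$, extends $O(q+1)$ positions beyond $Q$ on each side, and whose root triple is congruent to $\nu$.
\end{lemma}
\begin{proof}
Let $u$ be the lowest vertex whose interval contains $Q$. Consider the vertices below $u$ that meet $Q$ but are not contained in it. Such a vertex does not contain $Q$, so its first or last letter lies in $Q$. This is an own letter, so there are at most $q$ such vertices.

For these vertices and for $u$, replace every child subtree disjoint from $Q$ by a shortest one with the same label and the same length modulo $P$. If $u$ is not the root, replace the context above it by a shortest one with the same labels and the same displacement modulo $P$. There are finitely many labels and residues, so each replacement has $O(1)$ letters. The numbers of letters to the left and to the right of $Q$ are unchanged modulo $P$.
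\end{proof}

\begin{lemma}\label{lem:wrap}
Let $\mu$ be a node labelled in a branching component.
\begin{enumerate}[label=(\alph*)]
\item Every triple within $[0,n]$ that is congruent to $\mu$, and longer than a suitable constant, is a node.
\item For every derivation of $\mu$ there is a step of the component whose left part consists of this derivation and $O(1)$ other letters, and whose right part has $O(1)$ letters. The step has a top triple with the phase of $\mu$ that puts the derivation at its original positions. The same holds with left and right exchanged.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The label of $\mu$ derives a word of length $O(1)$ whose length is congruent modulo $P$ to that of $\mu$. So any sufficiently long triple congruent to $\mu$ contains a short node congruent to $\mu$, with both gaps at least $C$. Lemma~\ref{lem:geo}(c) joins the triple to this node.

(b) Take a rule $X\to\cdots X_1\cdots X_2\cdots$ with $X,X_1,X_2$ in the component. Continue from $X_1$ by a fixed ladder to the label of $\mu$, and insert the given derivation there. Expand all other nonterminals, including $X_2$, to shortest words. Place the tree so that the inserted derivation is at its original positions. A ladder joins the root to $\mu$, so the root has the phase of $\mu$. The step from $X$ to $X_2$ is the required one.
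\end{proof}

\begin{lemma}\label{lem:branch}
Let $C_2$ be sufficiently large. Consider a sparse ladder with $k$ steps, or a closed piece with $k=0$, whose root is labelled in a branching component. Suppose that it has size $M$ and $b$ bad positions. Then it has a plan with at most two selections and no rail ladders that loses $O(b+k+\delta M+B)$ positions.
\end{lemma}
\begin{proof}
Let $\nu$ be the root node of the piece. We first find a packing of the piece by at most two nodes congruent to $\nu$ that cover all but $O(1)$ of its positions. We call these nodes \emph{hosts}. For a closed piece the host is $\nu$.

For a sparse ladder deriving $(\nu,\nu')$, both sides have length at least $C_2$. Let $C'$ be a large constant. Choose triples $\mu_1$ in the left side and $\mu_2$ in the right side, both congruent to $\nu$, that leave between $C'$ and $C'+P$ positions at each end of their side. If $C_2$ is large in terms of $C'$, they are nodes by Lemma~\ref{lem:wrap}(a). By Lemma~\ref{lem:wrap}(b), put $\mu_1$ in the left part of a step $\sigma_1$, and $\mu_2$ in the right part of a step $\sigma_2$.

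Shift the short parts of the two steps by multiples of $P$, so that the right gap from $\nu$ to the top of $\sigma_1$, and the left gap from the bottom of $\sigma_1$ to the top of $\sigma_2$, lie in $[C,C+P)$. The other four gaps in the sequence $\nu,\sigma_1,\sigma_2,\nu'$ are at least $C'-O(1)\ge C$. By Lemma~\ref{lem:geo}(c), the nodes $\mu_1,\mu_2$ form a packing of $(\nu,\nu')$.

Now take a host $\mu$ with support $H$. If $|H|<B$, we give it up. Otherwise let $m=\lceil|H|/B\rceil$, and let $C_3$ be a large constant. Choose a node $\mu'$ of length $O(1)$, congruent to $\mu$, such that the right gap from $\mu$ to $\mu'$ lies in $[C_3m,C_3m+P)$. The left gap is $|H|-O(m)\ge C$. So $\pi=(\mu,\mu')$ is a left-oriented item, and $\{\pi\}$ is a packing of $\mu$. The usable blocks of $\pi$ cover all but $O(m+B)$ positions of $H$.

Call a position of the piece \emph{loose} if it is bad or is an own letter of one of the $k$ steps. There are at most $b+2k$ loose positions. The parent of any other position of the piece does not contain the hole and has size at most $T$.

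Let $Q$ be a usable block with $q$ loose positions. Remove $C_4(q+T)$ positions from each end of $Q$, for a large constant $C_4$, and call the rest $Q'$. If $Q'$ is empty, we choose no option for $Q$. Otherwise consider the derivation of $\nu$ given by $\cD$, with the hole of $\iota$ filled arbitrarily. A position of $Q'$ whose parent is not contained in $Q'$ is either loose or within distance $T$ of an end of $Q'$. So there are at most $q+2T$ such positions.

Apply Lemma~\ref{lem:complete} to $Q'$, and then Lemma~\ref{lem:wrap}(b). We obtain a step whose top triple has the phase of $\nu$ and whose right part has $O(1)$ letters. Its left part agrees with $\cD$ on $Q'$ and extends $O(q+T)$ positions beyond $Q'$. These implied constants do not depend on $C_3$ or $C_4$. For large $C_4$, the left part therefore lies in $Q$ and avoids its first $C_1$ positions. For large $C_3$, the at most $m$ steps obtained in this way fit within the capacity of $\pi$. Lemma~\ref{lem:place} turns them into a knapsack selection.

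We lose $O(q+T)$ positions in each usable block. Summing over the blocks and the hosts gives $O(b+k+TM/B+B)$ lost positions, which proves the lemma.
\end{proof}

\subsection{Putting the pieces together (proof of Theorem~\ref{thm:plan})}
At each scale, cut $\cD$ by Lemma~\ref{lem:cut}. Give up the dense windows with $\kappa(W)>\delta^{12}$ and the closed pieces covered by Lemma~\ref{lem:nonbranch}(a). For all other pieces use the plans of Lemmas~\ref{lem:dense}, \ref{lem:nonbranch}(b) and~\ref{lem:branch}. There are $O(N)$ pieces, and each costs $O(\delta GT)$. So the total cost is $O(\delta|\iota|)$.

A dense window $W$ has size at most $gk_W$. So the dense windows that we give up have total size at most $\delta^{-13}\sum_Wk_W\kappa(W)$, where the sum is over the windows of order $t+1$. By Lemma~\ref{lem:entropy} and \eqref{eq:par}, the average of this bound over the $h$ scales is
\[
O(\delta^{-13}\ell|\iota|/h)=O(\delta|\iota|).
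\]

The other lost positions are bounded by a constant times the sum of four terms: the number of bad positions, the number of steps in sparse ladders, $\delta|\iota|$, and $NB$. The first is $O(\delta|\iota|)$ on average by Observation~\ref{obs:bad}. The second is $O(\delta|\iota|)$ by Lemma~\ref{lem:cut}. The last is at most $\delta|\iota|$ because $B\le\delta GT$. Thus $O(\delta|\iota|)$ positions are lost on average. This proves Theorem~\ref{thm:plan}, and with it Theorem~\ref{thm:main}.\qed

\end{document}
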